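\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{ex}[defn]{Example}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\NC}{\mathrm{NC}}
\newcommand{\up}{\nearrow}
\newcommand{\dn}{\searrow}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Admissible sequences and noncrossing partitions]{Admissible sequences, projective modules, and shellability of the noncrossing partitions of a Coxeter group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the poset of noncrossing partitions is EL-shellable for every Coxeter group of finite rank and every Coxeter element. This answers a question of Delucchi, Paolini, and Salvetti; the answer was known for finite groups, affine groups, and groups of rank three. A cover is labeled by its reflection and by a sign that records whether the Coxeter length goes up or down. The proof attaches a quiver to each noncrossing partition and detects the reflections that shorten the partition by the modules that a complete (+)-admissible sequence annihilates. As an application, the proper part of the poset is homotopy equivalent to a wedge of spheres indexed by the noncrossing partitions of full support.
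\end{abstract}
\maketitle

\section*{Introduction}

A noncrossing partition of a Coxeter group $W$, with respect to a Coxeter element $c$, is an element obtained by writing $c$ as a product of as few reflections as possible and multiplying out an initial segment of the factors. The noncrossing partitions form a graded poset $\NC=[1,c]$, which Bessis \cite{bes} and Brady and Watt \cite{bw} made the basis of the dual approach to Artin groups. A graded poset is EL-shellable \cite{bj} if its covers can be labeled so that each interval has exactly one increasing maximal chain and that chain is lexicographically first. Athanasiadis, Brady, and Watt \cite{abw} proved that $\NC$ is EL-shellable when $W$ is finite. Paolini and Salvetti \cite{ps} proved it when $W$ is affine, as a step in their proof of the $K(\pi,1)$ conjecture for affine Artin groups. Following the program laid out in \cite{pao}, Delucchi, Paolini, and Salvetti asked whether $\NC$ is EL-shellable in general \cite[Section 1.1]{dps}, and showed that it is in rank three.

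For an arbitrary $W$, the strongest results in this direction that we know of concern connectedness. Any two maximal chains of $\NC$ are connected by Hurwitz moves \cite{is,bdsw}, and Wegener \cite{weg} has recently extended this to all intervals $[1,u]$ of $\NC$. Other general tools have been introduced by Gobet \cite{gob}. The poset is infinite when $W$ is, and it need not be a lattice. The proofs in \cite{ps,dps} order the reflections with the help of the axis of $c$ in a Euclidean space or in the hyperbolic plane.

We answer the question affirmatively for all $W$ of finite rank and all $c$ (Theorem \ref{main}). The label of a cover $u\lessdot ut$ consists of the reflection $t$ and the sign of $\ell(ut)-\ell(u)$, where $\ell$ is the Coxeter length. Negative labels come first, and labels of equal sign are compared by any convex order on the positive roots. It follows that $\NC$ is an increasing union of finite EL-shellable posets and that each of its open intervals is homotopy equivalent to an explicit wedge of spheres (Theorem \ref{spheres}). For the proper part of $\NC$ the spheres correspond to the noncrossing partitions that lie in no proper standard parabolic subgroup (Corollary \ref{full}). The labelings of \cite{abw,ps,dps} use the reflection alone. For convex orders the sign cannot be dropped (Example \ref{sign}), and we do not decide whether some other order on the reflections always makes it unnecessary.

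The method has a parallel in the paper of Kleiner and Pelley \cite{kp}. To show that the powers of a Coxeter element in an infinite irreducible Weyl group of symmetric type are reduced, they translate a question about lengths into one about modules. Along the word of a (+)-admissible sequence, the dimension vector of an indecomposable module can turn negative only if the reflection functors annihilate the module, and the modules that are annihilated have very special homomorphisms. We make a similar translation for each noncrossing partition $u$, although $u$ is usually not given by an admissible sequence of simple reflections of $W$. We attach to $u$ a quiver of its own, on which $u$ acts as the word of a complete (+)-admissible sequence. A reflection below $u$ then shortens $u$ exactly when that sequence annihilates the corresponding modules, that is, when they are projective. This yields a bound and a positivity statement (Theorem \ref{proj}), and everything else is deduced from these two facts.

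Several other ingredients have a history. The correspondence between noncrossing partitions and subcategories is due to Ingalls and Thomas \cite{it} and to Igusa, Schiffler, and Thomas \cite{is}. We reach noncrystallographic groups by the unfolding that goes back to Lusztig \cite{lus}; see \cite{cri,heng}. Embeddings of this kind and exceptional sequences are also among the sources of \cite{weg}. For finite $W$, Biane and Josuat-Verg\`es \cite{bjv} split the covers of $\NC$ according to the Bruhat order, and Section \ref{cones} extends a part of their theory to all $W$. The removal of peaks from a chain is adapted from \cite{bdsw}, and the use of convex orders follows Dyer's shelling of Bruhat intervals \cite{dy3}.

The paper is arranged as follows. Section \ref{prelim} fixes the notation and states the known results we rely on. In Section \ref{quiver} we construct the quiver of a noncrossing partition; representations are not used after that. In Section \ref{cones} we show that the roots below a noncrossing partition generate a simplicial cone, and that the faces of these cones govern the Coxeter length on $\NC$. The main results are proved in Section \ref{shell}, and Section \ref{divisible} carries EL-shellability over to divisible noncrossing partitions.

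\section{Preliminaries}\label{prelim}

Our general references are \cite{bb} for Coxeter groups and \cite{ars} for quivers.

We fix a Coxeter group $W$ with simple reflections $s_1,\dots,s_n$, and put $c=s_1\cdots s_n$. Since the numbering is arbitrary, $c$ is an arbitrary Coxeter element. Let $m_{ij}$ be the order of $s_is_j$, let $\ell$ be the length function, and let $T$ be the set of reflections. The group acts faithfully on the real vector space $V$ with basis $\alpha_1,\dots,\alpha_n$ and symmetric form $(\alpha_i,\alpha_j)=-2\cos(\pi/m_{ij})$. A reflection $t$ has a positive root $\beta_t$, it acts by $t(x)=x-(\beta_t,x)\beta_t$, and for $w\in W$ we have
\begin{equation}\label{length}
\ell(wt)<\ell(w)\iff w(\beta_t)<0.
\end{equation}
Define a bilinear form on $V$ by letting $\la\alpha_i,\alpha_j\ra$ equal $(\alpha_i,\alpha_j)$ if $i<j$, $1$ if $i=j$, and $0$ if $i>j$. Then $(x,y)=\la x,y\ra+\la y,x\ra$.

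\begin{defn}
The {\it rank} $\rk u$ of $u\in W$ is the least $k$ such that $u=t_1\cdots t_k$ with all $t_i\in T$. Such a sequence $(t_1,\dots,t_k)$ with $k=\rk u$ is a {\it factorization} of $u$. We write $u\le v$ if $\rk u+\rk(u^{-1}v)=\rk v$, and $u\lessdot v$ if in addition $u^{-1}v\in T$. The poset of {\it noncrossing partitions} is $\NC=\{u\in W\,|\,u\le c\}$. A {\it Hurwitz move} replaces two consecutive terms $t,t'$ of a factorization either by $tt't,t$ or by $t',t'tt'$.
\end{defn}

\begin{rmk}\label{basic}
Hurwitz moves show that the product of any subsequence of a factorization of $v$ is $\le v$. Hence $u\le v$ implies $u^{-1}v\le v$ and $vu^{-1}\le v$. The elements covered by $v$ are the $vt$ with $t\in T$, $t\le v$. The elements of $[u,v]$ covering $u$ are the $ut$ with $t\le u^{-1}v$, and also the $tu$ with $t\le vu^{-1}$. The {\it Kreweras complement} $\kappa(u)=u^{-1}c$ is an anti-automorphism of $\NC$.
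\end{rmk}

The first result we need is \cite[Theorem 1.4]{is}; see also \cite{bdsw}.

\begin{thm}\label{hurwitz}
The sequence $(s_1,\dots,s_n)$ is a factorization of $c$, and every factorization of $c$ is obtained from it by Hurwitz moves.
\end{thm}

The second is the dihedral case of Dyer's theory of reflection subgroups \cite[Section 3]{dy1}, \cite[Theorem 1.4]{dy2}.

\begin{thm}\label{dyer}
Let $D\subset W$ be generated by two distinct reflections. Then $D$ is a Coxeter group with respect to a canonical pair of reflections, with set of reflections $D\cap T$; let $\ell_D$ be its length function. If $x_0$ is the shortest element of a coset $xD$, then for all $d\in D$ and $q\in D\cap T$ we have $\ell(x_0dq)<\ell(x_0d)$ if and only if $\ell_D(dq)<\ell_D(d)$.
\end{thm}

The following notions are those of \cite{bj}. As in \cite{ps,dps}, the poset may be infinite.

\begin{defn}
Suppose that the covers of a bounded graded poset are labeled by the elements of a totally ordered set. A maximal chain of an interval is {\it increasing} or {\it decreasing} if its labels, read from the bottom, strictly increase or strictly decrease. The labeling is an {\it EL-labeling} if every closed interval has exactly one increasing maximal chain, and the label sequence of this chain lexicographically precedes those of all other maximal chains of the interval. A poset that has an EL-labeling is {\it EL-shellable}. A {\it shelling} of an interval is a finite or infinite list $F_1,F_2,\dots$ of all its maximal chains such that, whenever $i<j$, there are $y\in F_j\setminus F_i$ and $h<j$ with $F_j\setminus\{y\}\subset F_h$.
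\end{defn}

Consider now any real vector space with a bilinear form $\la\ ,\ \ra$. For a vector $\gamma$ with $\la\gamma,\gamma\ra=1$, put $\sigma_\gamma(x)=x-(\la\gamma,x\ra+\la x,\gamma\ra)\gamma$. Call a sequence $\gamma_1,\dots,\gamma_k$ of such vectors {\it triangular} if $\la\gamma_j,\gamma_i\ra=0$ for $i<j$. The next fact is well known, and we include its short proof.

\begin{prop}\label{triangular}
A triangular sequence $\gamma_1,\dots,\gamma_k$ is linearly independent, and the product $w=\sigma_{\gamma_1}\cdots\sigma_{\gamma_k}$ depends only on its span $U$.
\end{prop}
\begin{proof}
The Gram matrix is unitriangular, so the vectors are independent and the form is nondegenerate on $U$. For a vector $x$, put $x'=\sigma_{\gamma_{i+1}}\cdots\sigma_{\gamma_k}(x)$. Triangularity gives
$$\la\gamma_i,w(x)\ra=\la\gamma_i,\sigma_{\gamma_i}(x')\ra=-\la x',\gamma_i\ra=-\la x,\gamma_i\ra.$$
Thus $w(x)-x$ is the unique $z\in U$ with $\la y,z\ra=-\la x,y\ra-\la y,x\ra$ for all $y\in U$.
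\end{proof}

Let $Q$ be a finite quiver without oriented cycles, not necessarily connected. Number its vertices $1,\dots,N$ so that each arrow goes from a smaller number to a larger one. By a module we mean a finite-dimensional representation over $\mathbb C$. The Euler form on $\mathbb Z^N$ satisfies
$$\la\dim X,\dim Y\ra=\dim\Hom(X,Y)-\dim\Ext^1(X,Y).$$
The standard basis is triangular, and its reflections $\sigma_1,\dots,\sigma_N$ generate the Weyl group of $Q$. The images of the basis vectors under this group are the {\it real roots}; each of them is positive or negative.

A sequence of vertices is {\it (+)-admissible} if each term is a sink after the arrows at the preceding terms have been reversed in turn. It {\it annihilates} a module if the corresponding composition of reflection functors sends the module to zero. The sequence $K=N,\dots,1$ is (+)-admissible and {\it complete}, meaning that it contains each vertex once. As in \cite{kp}, its word is $w(K)=\sigma_1\cdots\sigma_N$. The following statement is due to Bernstein, Gelfand, and Ponomarev \cite{bgp}; see also \cite[Theorems 1.1 and 4.1]{kp} and \cite[Section VIII.2]{ars}.

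\begin{thm}\label{bgp}
Let $X$ be an indecomposable module. If $X$ is projective, then $K$ annihilates $X$ and $w(K)(\dim X)<0$. Otherwise $K$ does not annihilate $X$, and $w(K)(\dim X)>0$.
\end{thm}

An indecomposable module $X$ is {\it exceptional} if $\Ext^1(X,X)=0$. A sequence of exceptional modules $X_1,\dots,X_r$ is {\it exceptional} if $\Hom(X_j,X_i)=0=\Ext^1(X_j,X_i)$ for $i<j$. For parts (a) and (c) below see \cite{cb,sch}. Part (b) is in \cite[Section 4]{is}; it combines Theorem \ref{hurwitz} for the Weyl group of $Q$ with the braid group action of \cite{cb}.

\begin{thm}\label{exc}
\begin{itemize}
\item[(a)] An exceptional module is determined up to isomorphism by its dimension vector.
\item[(b)] If $\gamma_1,\dots,\gamma_N$ are positive real roots with $\sigma_{\gamma_1}\cdots\sigma_{\gamma_N}=w(K)$, then they are the dimension vectors of an exceptional sequence.
\item[(c)] If $Y_1,\dots,Y_r$ is an exceptional sequence, the modules $X$ with $\Hom(Y_i,X)=0=\Ext^1(Y_i,X)$ for all $i$ form a subcategory closed under kernels, cokernels, and extensions. It is equivalent to the category of modules over a quiver with $N-r$ vertices and no oriented cycles.
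\end{itemize}
\end{thm}

\section{The quiver of a noncrossing partition}\label{quiver}

We first unfold $W$ into the Weyl group of a quiver. Define polynomials in $\mathbb Z[x]$ by $[0]=0$, $[1]=1$, and $[j+1]=x[j]-[j-1]$. For $m\ge3$, the ring $R_m=\mathbb Z[x]/([m])$ has the basis $[1],\dots,[m-1]$, in which multiplication by $x$ is the adjacency matrix of a path with $m-1$ vertices. The substitution $x\mapsto2\cos(\pi/m)$ is a homomorphism $R_m\to\mathbb R$ that sends $[j]$ to $\sin(j\pi/m)/\sin(\pi/m)$.

Let $R$ be the tensor product of the rings $R_m$ over the finite values $m\ge3$ that occur among the $m_{ij}$; if there are none, $R=\mathbb Z$. Let $B$ be the product basis of $R$, which contains $1$. Denote by $x_m\in R$ the generator of the factor $R_m$, and put $x_2=0$ and $x_\infty=2$. We obtain a ring homomorphism $\varphi:R\to\mathbb R$ with $\varphi(x_m)=2\cos(\pi/m)$ and $\varphi(b)>0$ for all $b\in B$. Let $\tau(a)$ be the coefficient of $1$ in $a\in R$. Multiplication by each $x_m$, hence by each element of $R$, has a symmetric matrix in the basis $B$. Therefore
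\begin{equation}\label{coeff}
a=\sum_{b\in B}\tau(ba)\,b\qquad\text{for all }a\in R.
\end{equation}

Let $L$ be the free $R$-module with basis $e_1,\dots,e_n$. Define an $R$-bilinear form on $L$ by letting $\{e_i,e_j\}$ equal $-x_{m_{ij}}$ if $i<j$, $1$ if $i=j$, and $0$ if $i>j$. Extend $\varphi$ to a map $L\to V$ by $\varphi(\sum a_ie_i)=\sum\varphi(a_i)\alpha_i$, so that $\varphi(\{y,z\})=\la\varphi(y),\varphi(z)\ra$.

\begin{defn}
From now on $Q$ is the quiver with vertices $(i,b)$, where $1\le i\le n$ and $b\in B$, and with $\tau(bb'x_{m_{ij}})$ arrows $(i,b)\to(j,b')$ for $i<j$. We identify its lattice of dimension vectors with $L$ by sending the basis vector at $(i,b)$ to $be_i$. The Euler form of $Q$ is then $\la y,z\ra=\tau(\{y,z\})$.
\end{defn}

For $\gamma\in L$ with $\{\gamma,\gamma\}=1$, put $\rho_\gamma(y)=y-(\{\gamma,y\}+\{y,\gamma\})\gamma$. This is an $R$-linear involution that preserves the quadratic form $\{y,y\}$. By \eqref{coeff}, the vectors $b\gamma$, $b\in B$, are orthonormal for the Euler form, and
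\begin{equation}\label{block}
\rho_\gamma=\prod_{b\in B}\sigma_{b\gamma},
\end{equation}
where the factors commute.

\begin{prop}\label{unfold}
\begin{itemize}
\item[(a)] The assignment $s_i\mapsto\rho_{e_i}$ defines an action of $W$ on $L$ by elements of the Weyl group of $Q$. The map $\varphi:L\to V$ is equivariant, and $c$ acts as the word of a complete (+)-admissible sequence on $Q$.
\item[(b)] For each $t\in T$ there is a $\gamma_t\in L$ such that $\{\gamma_t,\gamma_t\}=1$, $\varphi(\gamma_t)=\beta_t$, $t$ acts as $\rho_{\gamma_t}$, and all $b\gamma_t$, $b\in B$, are positive real roots of $Q$.
\end{itemize}
\end{prop}
\begin{proof}
(a) Let $i\ne j$ and $m=m_{ij}<\infty$. The full subquiver on the vertices $(i,b)$ and $(j,b)$ is a disjoint union of quivers of type $A_{m-1}$. By \eqref{block}, $\rho_{e_i}\rho_{e_j}$ is a Coxeter element of the corresponding parabolic subgroup, so it has order $m$. Thus the relations of $W$ hold. Equivariance is checked on the generators, and the claim about $c$ follows from \eqref{block}.

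(b) Write $\beta_t=w(\alpha_i)$ and put $\gamma_t=w(e_i)$. The first three properties follow from (a), because $w\rho_{e_i}w^{-1}=\rho_{w(e_i)}$. The vector $b\gamma_t=w(be_i)$ is a real root of $Q$. It is not negative, since $\varphi$ takes negative vectors to negative vectors and $\varphi(b\gamma_t)=\varphi(b)\beta_t>0$.
\end{proof}

We fix the vectors $\gamma_t$ once and for all.

\begin{prop}\label{lift}
Let $(t_1,\dots,t_n)$ be a factorization of $c$.
\begin{itemize}
\item[(a)] The sequence $\beta_{t_1},\dots,\beta_{t_n}$ is triangular.
\item[(b)] The vectors $b\gamma_{t_i}$, listed by increasing $i$, are the dimension vectors of an exceptional sequence over $Q$.
\end{itemize}
\end{prop}
\begin{proof}
(a) This holds for $(s_1,\dots,s_n)$. Let $\beta,\beta'$ be consecutive terms of a triangular sequence of roots, and put $a=\la\beta,\beta'\ra=(\beta,\beta')$. Up to signs, a Hurwitz move replaces them by $\beta'-a\beta,\ \beta$ or by $\beta',\ \beta-a\beta'$. The new sequence is triangular, so Theorem \ref{hurwitz} applies.

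(b) By \eqref{block} and Proposition \ref{unfold}, these $n|B|$ vectors satisfy the hypothesis of Theorem \ref{exc}(b).
\end{proof}

For a reflection $t\le c$ and $b\in B$, we denote by $X_{t,b}$ the exceptional module of dimension vector $b\gamma_t$. These modules are pairwise nonisomorphic. Indeed, if $b\gamma_t=b'\gamma_{t'}$, then applying $\varphi$ gives $t=t'$, and orthonormality gives $b=b'$.

\begin{defn}
For $u\in\NC$, let $V(u)\subset V$ be the span of the roots $\beta_t$ with $t\le u$, and let $P(u)=\{t\in T\,|\,t\le u,\ \ell(ut)<\ell(u)\}$.
\end{defn}

\begin{prop}\label{span}
Let $u,v\in\NC$.
\begin{itemize}
\item[(a)] The roots of any factorization of $u$ form a basis of $V(u)$.
\item[(b)] If $V(u)=V(v)$, then $u=v$.
\item[(c)] If $u\le v$, then $V(v)=V(u)\oplus V(u^{-1}v)=V(vu^{-1})\oplus V(u)$, and $\la y,x\ra=0$ for all $y\in V(u^{-1}v)$, $x\in V(u)$.
\end{itemize}
\end{prop}
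\begin{proof}
Let $k=\rk u$ and fix a factorization $(t_{k+1},\dots,t_n)$ of $\kappa(u)$. It extends each factorization of $u$ to one of $c$. By Proposition \ref{lift}(a), the equations $\la\beta_{t_j},x\ra=0$, $j>k$, define a subspace of dimension $k$, and the roots of each factorization of $u$ are a basis of it. Every reflection $t\le u$ occurs in some factorization of $u$, so this subspace is $V(u)$. This proves (a). Part (b) follows from Proposition \ref{triangular}, and (c) follows from (a) and Proposition \ref{lift}(a).
\end{proof}

Keep the notation of this proof. Let $\mathcal A_u$ be the subcategory that Theorem \ref{exc}(c) associates to the modules $X_{t_j,b}$ with $j>k$. It is equivalent to the category of modules over a quiver $Q_u$ with $k|B|$ vertices, which we call the {\it quiver of $u$}. By Proposition \ref{lift}(b), $\mathcal A_u$ contains $X_{t,b}$ for all $t\le u$ and $b\in B$.

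\begin{thm}\label{proj}
Let $u\in\NC$ and let $K$ be a complete (+)-admissible sequence on $Q_u$.
\begin{itemize}
\item[(a)] For a reflection $t\le u$ and $b\in B$, the following are equivalent.
\begin{enumerate}
\item[(i)] $t\in P(u)$.
\item[(ii)] $K$ annihilates $X_{t,b}$, viewed as a module over $Q_u$.
\item[(iii)] $X_{t,b}$ is projective in $\mathcal A_u$.
\end{enumerate}
\item[(b)] $|P(u)|\le\rk u$.
\item[(c)] If $t\in P(u)$, then $\la\beta_t,\beta_{t'}\ra\ge0$ for all reflections $t'\le u$.
\end{itemize}
\end{thm}
\begin{proof}
(a) The inclusion of $\mathcal A_u$ is exact and preserves $\Hom$ and $\Ext^1$. So it induces a map $\iota$ from the lattice of $Q_u$ to $L$ that preserves the Euler form and takes positive vectors to positive vectors. The simple objects of $\mathcal A_u$, in the order opposite to $K$, give a triangular sequence of $k|B|$ vectors of $L$ that generates the image of $\iota$. If $(t_1,\dots,t_k)$ is a factorization of $u$, the vectors $b'\gamma_{t_i}$, $b'\in B$, form another triangular sequence of $k|B|$ vectors in that image. The two sequences have the same real span. By Proposition \ref{triangular} and \eqref{block}, we get $u\circ\iota=\iota\circ w(K)$.

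Let $d$ be the dimension vector of $X_{t,b}$ over $Q_u$. Then
$$\varphi\iota\big(w(K)(d)\big)=\varphi\big(u(b\gamma_t)\big)=\varphi(b)\,u(\beta_t).$$
By Theorem \ref{bgp}, $w(K)(d)$ is positive or negative, and the displayed formula shows that it has the sign of $u(\beta_t)$. Now apply \eqref{length} and Theorem \ref{bgp}.

(b) The category $\mathcal A_u$ has $k|B|$ indecomposable projective objects up to isomorphism. By (a), they include the $|P(u)|\,|B|$ modules $X_{t,b}$ with $t\in P(u)$.

(c) By \eqref{coeff}, the coefficient of $b$ in $\{\gamma_t,\gamma_{t'}\}$ is $\la b\gamma_t,\gamma_{t'}\ra$. By (a), it equals $\dim\Hom(X_{t,b},X_{t',1})\ge0$. Applying $\varphi$ gives the inequality.
\end{proof}

\section{Cones of noncrossing partitions}\label{cones}

\begin{defn}
A cover $x\lessdot y$ in $\NC$ is an {\it up cover} if $\ell(x)<\ell(y)$, and a {\it down cover} if $\ell(x)>\ell(y)$; every cover is one or the other. An {\it up chain} from $u$ to $v$ is a maximal chain of $[u,v]$ consisting of up covers, and we write $u\up v$ if there is one. {\it Down chains} and the relation $u\dn v$ are defined likewise. Both relations are reflexive. For $u\in\NC$, let $C(u)\subset V(u)$ be the set of nonnegative linear combinations of the roots $\beta_t$ with $t\le u$.
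\end{defn}

\begin{prop}\label{dihedral}
Let $x\lessdot y\lessdot z$ and $u\le v$ in $\NC$.
\begin{itemize}
\item[(a)] There is a $y'$ with $x\lessdot y'\lessdot z$ and $\ell(y')<\max(\ell(x),\ell(z))$.
\item[(b)] If $x\lessdot y\lessdot z$ is an up chain, there is another up chain from $x$ to $z$.
\item[(c)] There is an $m\in\NC$ with $u\dn m\up v$. In particular, $1\up v$.
\end{itemize}
\end{prop}
\begin{proof}
Let $D$ be generated by $x^{-1}y$ and $y^{-1}z$. In the notation of Theorem \ref{dyer}, write $x=x_0d_1$, $y=x_0d_2$, $z=x_0d_3$. The lengths $\ell_D(d_1)$ and $\ell_D(d_3)$ have the same parity. In a dihedral group every element of odd length is a reflection. So each $d\in D$ whose length has the other parity gives a chain $x\lessdot x_0d\lessdot z$, and the directions of its covers can be read from $\ell_D$.

(a) One of $d_1,d_3$ is different from $1$. Take a $d$ that is shorter than this element by one.

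(b) Here $d_2$ is neither $1$ nor a longest element of $D$. Take the other element $d$ of the same length.

(c) Choose a maximal chain of $[u,v]$ for which the sum of the lengths is least. By (a), no up cover in it is followed by a down cover. For the last claim, note that no down cover starts at $1$.
\end{proof}

\begin{thm}\label{simplicial}
Let $u,v\in\NC$.
\begin{itemize}
\item[(a)] $C(u)$ is a simplicial cone of dimension $\rk u$. Its facets are the cones $C(w)$ for the up covers $w\lessdot u$.
\item[(b)] The map $w\mapsto C(w)$ is a bijection from $\{w\,|\,w\up u\}$ onto the set of faces of $C(u)$. For $w,w'$ in this set, $C(w)\subset C(w')$ if and only if $w\up w'$.
\item[(c)] If $u\dn v$, the relative interior of $C(u)$ is contained in that of $C(v)$.
\end{itemize}
\end{thm}
\begin{proof}
(a) We use induction on $k=\rk u$. The cases $k\le1$ are clear, so let $k\ge2$. Write $P(u)=\{t_1,\dots,t_p\}$ and $w_i=ut_i$. We have $1\le p\le k$ by Proposition \ref{dihedral}(c) and Theorem \ref{proj}(b). The functional $f_i=\la\beta_{t_i},-\ra$ on $V(u)$ is nonnegative on $C(u)$ by Theorem \ref{proj}(c). By Proposition \ref{span}, its kernel is $V(w_i)$, and these $p$ hyperplanes are distinct.

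Fix $i$. By induction, $C(w_i)$ is simplicial, and each of its $k-1$ facets is $C(x)$ for an up cover $x\lessdot w_i$. By Proposition \ref{dihedral}(b), $x\lessdot w_j$ for some $j\ne i$, whence $V(x)=V(w_i)\cap V(w_j)$. Different facets have different spans, so they give different indices $j$. It follows that $p=k$ and that the facets of $C(w_i)$ are cut out by the $f_j$ with $j\ne i$. Hence these $f_j$ are linearly independent on $V(w_i)$, and
$$C(w_i)=\{\xi\in V(u)\,|\,f_i(\xi)=0,\ f_j(\xi)\ge0\text{ for }j\ne i\}.$$
Thus $f_1,\dots,f_k$ are linearly independent, and the inequalities $f_j\ge0$ define a simplicial cone $C'\supset C(u)$ with facets $C(w_1),\dots,C(w_k)$. Since $k\ge2$, $C'$ is the sum of its facets, which lie in $C(u)$. Therefore $C'=C(u)$.

(b) Iterate (a) and use Proposition \ref{span}(b).

(c) We may assume that $u\lessdot v$. Suppose a relative interior point of $C(u)$ lies in a facet $C(w)$ of $C(v)$. Then $C(u)\subset C(w)$, so $V(u)=V(w)$ by dimension, and $u=w$. This is impossible, because $w\lessdot v$ is an up cover.
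\end{proof}

\begin{cor}\label{valley}
For $u\le v$ in $\NC$, there is exactly one $m=m(u,v)$ with $u\dn m\up v$. The cone $C(m)$ is the smallest face of $C(v)$ that contains $C(u)$.
\end{cor}
\begin{proof}
Existence is Proposition \ref{dihedral}(c). By Theorem \ref{simplicial}, $C(m)$ is a face of $C(v)$ whose relative interior contains that of $C(u)$. This determines $C(m)$, and so it determines $m$.
\end{proof}

Call a reflection $t$ {\it extreme} for $w\in\NC$ if $t\up w$, that is, if $\beta_t$ spans an extreme ray of $C(w)$. There are $\rk w$ such reflections.

\begin{prop}\label{extreme}
\begin{itemize}
\item[(a)] Let $u\up v$ and let $t\le u^{-1}v$ be a reflection. Then $ut\up v$ if and only if $t$ is extreme for $u^{-1}v$. In this case $u\lessdot ut$ is an up cover.
\item[(b)] The same holds with $tu$ and $vu^{-1}$ in place of $ut$ and $u^{-1}v$.
\item[(c)] An element of $\NC$ of rank two is the product, in some order, of its two extreme reflections.
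\end{itemize}
\end{prop}
\begin{proof}
(a) Put $w=u^{-1}v$ and let $\pi:V(v)\to V(v)/V(u)$ be the projection. It is bijective on $V(w)$ by Proposition \ref{span}(c). By Theorem \ref{simplicial}, $\pi C(v)$ is a simplicial cone whose extreme rays are the $\pi C(y)$ with $u\lessdot y\up v$, and each such $u\lessdot y$ is an up cover. If $y=ut$, then $\beta_t\in C(w)\cap C(y)$, so $\pi(\beta_t)$ spans the ray $\pi C(y)$. Since $C(w)\subset C(v)$, we conclude that $\pi C(w)=\pi C(v)$, and that these $t$ are exactly the extreme reflections for $w$.

(b) Repeat the argument with $w=vu^{-1}$ and $y=tu$.

(c) Let $\rk w=2$, and let $D$ be generated by the terms of a factorization of $w$. All reflections of $D$ are $\le w$, and by Theorem \ref{dyer} exactly $\ell_D(w)$ of them belong to $P(w)$. Theorem \ref{proj}(b) gives $\ell_D(w)=2$. So $w$ is a product of the two canonical generators of $D$, and both are extreme for $w$ by Theorem \ref{dyer}.
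\end{proof}

The Kreweras complement reduces down chains to up chains. Part (a) below parallels the dichotomy between relatively projective and relatively injective terms of an exceptional sequence, for which see \cite{isen}.

\begin{prop}\label{kreweras}
\begin{itemize}
\item[(a)] If $x\lessdot y$ is a down cover, then $\kappa(y)\lessdot\kappa(x)$ is an up cover.
\item[(b)] If $u\dn m$, then $\kappa$ gives a bijection between the down chains from $u$ to $m$ and the up chains from $\kappa(m)$ to $\kappa(u)$.
\end{itemize}
\end{prop}
\begin{proof}
Let $x\lessdot y=xt$ be any cover, and put $z=\kappa(y)$, $\delta=z^{-1}(\beta_t)$, and $t'=z^{-1}tz$. Then $\kappa(x)=tz$, $c=xtz=xzt'$, and $\delta=\pm\beta_{t'}$. By \eqref{length}, $x\lessdot y$ is an up cover if and only if $x(\beta_t)>0$, and $\kappa(y)\lessdot\kappa(x)$ is an up cover if and only if $\delta>0$. By Proposition \ref{lift}(a), the functional $f=\la\delta,-\ra$ vanishes on $V(x)$. Moreover $f(\beta_t)=1$, because $\delta-\beta_t\in V(z)$.

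Suppose that $x(\beta_t)$ and $\delta$ have the same sign $\varepsilon$. Then $\beta_{t'}=\varepsilon\delta$ and $c(\beta_{t'})=-\varepsilon\,x(\beta_t)<0$, so $t'\in P(c)$. By Theorem \ref{proj}(c), $\varepsilon f$ is nonnegative on $C(c)$. Evaluating at $\beta_t$ gives $\varepsilon=1$.

(a) We have just seen that $x(\beta_t)$ and $\delta$ cannot both be negative.

(b) In view of (a), it remains to show that a maximal chain of $[u,m]$ whose image is an up chain contains no up cover $x\lessdot y$. For such a cover, $f$ is nonnegative on $C(c)$ and vanishes on $C(x)\supset C(u)$. By Theorem \ref{simplicial}(c), $C(u)$ contains a relative interior point of $C(m)$. Hence $f$ vanishes on $C(m)\supset C(y)$, contrary to $f(\beta_t)=1$.
\end{proof}

\section{Shellability of noncrossing partitions}\label{shell}

\begin{defn}\label{labeling}
A total order $\prec$ on $T$ is {\it convex} if $\min_it_i\preccurlyeq t\preccurlyeq\max_it_i$ whenever $\beta_t$ is a nonnegative linear combination of $\beta_{t_1},\dots,\beta_{t_r}$. Given a convex order, we order $\{-1,+1\}\times T$ lexicographically and label the covers of $\NC$ by
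$$\lambda(x\lessdot y)=\begin{cases}(-1,\ x^{-1}y)&\text{for a down cover,}\\(+1,\ x^{-1}y)&\text{for an up cover.}\end{cases}$$
We call $x^{-1}y$ the {\it reflection} of the cover.
\end{defn}

\begin{rmk}
Convex orders exist: divide each positive root by the sum of its coordinates and compare the resulting vectors lexicographically. The reverse of a convex order is convex. The reflections of a maximal chain of $[u,v]$ form a factorization of $u^{-1}v$, so they are distinct.
\end{rmk}

\begin{prop}\label{monotone}
Fix a convex order on $T$.
\begin{itemize}
\item[(a)] If $u\up v$, there is exactly one up chain $u=y_0\lessdot\dots\lessdot y_r=v$ for which the sequence $y_{i-1}^{-1}y_i$ increases. If $r>0$, the first term of this sequence is the least reflection below $u^{-1}v$.
\item[(b)] The same holds with $y_iy_{i-1}^{-1}$ and $vu^{-1}$ in place of $y_{i-1}^{-1}y_i$ and $u^{-1}v$.
\item[(c)] If $u\dn m$, there is exactly one increasing down chain from $u$ to $m$. It is lexicographically first among the down chains from $u$ to $m$.
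\end{itemize}
\end{prop}
\begin{proof}
(a) We use induction on $r$, the cases $r\le1$ being trivial. Let $t_0$ be the least extreme reflection for $w=u^{-1}v$. By convexity, it is the least of all reflections below $w$. By Proposition \ref{extreme}(a), $u\lessdot ut_0$ is an up cover and $ut_0\up v$. The reflections of the increasing up chain from $ut_0$ to $v$ are below $w$ and differ from $t_0$. So we obtain an increasing up chain from $u$ to $v$.

Suppose there is another one. By induction it starts with $u\lessdot ut$, where $t\succ t_0$. The faces $C(ut)$ and $C(ut_0)$ of the simplicial cone $C(v)$ lie in a face $C(z)$ with $\rk z=\rk u+2$. By Proposition \ref{extreme}(a), the extreme reflections for $u^{-1}z$ are $t_0$ and $t$. Write $u^{-1}z=tt'$. Then $t'\ne t$ and $\beta_{t'}\in C(u^{-1}z)$, so $t'\prec t$ by convexity. By induction, the second reflection of our chain is the least reflection below $(ut)^{-1}v$. Since $t'\le(ut)^{-1}v$, that reflection is $\preccurlyeq t'\prec t$, a contradiction.

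(b) The proof is the same, with Proposition \ref{extreme}(b) in place of \ref{extreme}(a).

(c) We have $x^{-1}y=\kappa(x)\kappa(y)^{-1}$. Hence existence and uniqueness follow from Proposition \ref{kreweras}(b) and from part (b), applied to $\kappa(m)\up\kappa(u)$ and the reversed order. The down chains from $u$ to $m$ are finite in number, and it remains to show that the lexicographically first one is increasing. Any two consecutive covers of that chain form the first down chain between their endpoints, so we may assume that $w=u^{-1}m$ has rank two.

By Proposition \ref{extreme}(c), $w=qq'$, where $q,q'$ are the extreme reflections for $w$. By Propositions \ref{kreweras}(b) and \ref{extreme}(b), there are two down chains, and their last reflections are $q'$ and $q$. Their sequences of reflections are therefore $(q,q')$ and $(qq'q,q)$. The reflection $qq'q$ differs from $q$, and by convexity it lies weakly between $q$ and $q'$. If $q\prec q'$, then $q\prec qq'q$, so $(q,q')$ comes first and is increasing. If $q'\prec q$, then $qq'q\prec q$, so $(qq'q,q)$ comes first and is increasing.
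\end{proof}

We can now answer the question of \cite{dps}.

\begin{thm}\label{main}
Let $W$ be a Coxeter group of finite rank and let $c$ be a Coxeter element. For every convex order on $T$, the labeling $\lambda$ is an EL-labeling of $\NC=[1,c]$. In particular, $\NC$ is EL-shellable.
\end{thm}
\begin{proof}
Let $u<v$ and $m=m(u,v)$. An increasing maximal chain of $[u,v]$ is the same as an increasing down chain followed by an increasing up chain. By Corollary \ref{valley}, the two parts must meet at $m$. By parts (a) and (c) of Proposition \ref{monotone}, there is exactly one such chain $F$.

Different covers starting at the same element have different labels, and the rest of $F$ after its first cover is increasing. By induction on the rank of the interval, it suffices to prove that the first label of $F$ is the least among the labels of the covers $u\lessdot y\le v$. If such a cover is a down cover, then $u\dn y\dn m(y,v)\up v$, whence $m(y,v)=m$. Thus the cover begins a down chain from $u$ to $m$.

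If $m=u$, it follows that all the covers $u\lessdot y\le v$ are up covers, and the claim is contained in Proposition \ref{monotone}(a). If $m\ne u$, the first label of $F$ has sign $-1$, so it precedes the label of every up cover. It is the least among the labels of the down covers by Proposition \ref{monotone}(c).
\end{proof}

\begin{ex}\label{sign}
Let $W$ be of type $\tilde A_3$, with $m_{12}=m_{23}=m_{34}=m_{14}=3$ and $m_{13}=m_{24}=2$. The reflection $t=s_1s_4s_1$ has the root $\alpha_1+\alpha_4$. The equalities $s_1s_3s_4=s_3ts_1$ and $s_1s_2s_4=s_4ts_2$ show that $s_2s_3$, $s_3t$, and $ts_2$ all belong to $\NC$. Write any one of these products as $qq'$. It has the factorizations $(q',qq'q)$ and $(qq'q,q)$, and $qq'q$ has the root $\beta_q+\beta_{q'}$. If $q'\prec q$ in a convex order, both factorizations are increasing. We cannot have $s_2\prec s_3\prec t\prec s_2$, so no convex order makes the labeling by reflections alone an EL-labeling.
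\end{ex}

For infinite $W$, the lexicographic order on maximal chains need not be a well-order, so the topological consequences of Theorem \ref{main} call for a separate argument.

\begin{thm}\label{spheres}
Let $u\le v$ in $\NC$ with $r=\rk v-\rk u\ge2$.
\begin{itemize}
\item[(a)] For each $N\ge n$, the finite poset $\{x\in\NC\,|\,\ell(x)\le N\}$ is graded of rank $n$, and $\lambda$ restricts to an EL-labeling of it.
\item[(b)] The interval $[u,v]$ has a shelling.
\item[(c)] The order complex of the open interval $(u,v)$ is homotopy equivalent to a wedge of spheres of dimension $r-2$, one for each $x$ with $u\up x\dn v$. In particular, $\NC$ is homotopy Cohen--Macaulay.
\end{itemize}
\end{thm}
\begin{proof}
(a) Along an increasing chain, $\ell$ first decreases and then increases, so its maximum is attained at an end. Hence the subposet contains the increasing chain between any two of its comparable elements. It also contains $1$ and $c$, and the statement follows from Theorem \ref{main}.

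(b) List the maximal chains of $[u,v]$ according to the maximum of $\ell$ on the chain, breaking ties lexicographically. Each chain has finitely many predecessors. For a chain $G$ of $[u,v]$ containing $u$ and $v$, let $\overline G$ be obtained by filling each gap of $G$ with the increasing chain. By the observation in (a) and Theorem \ref{main}, $\overline G$ is the earliest maximal chain containing $G$.

Say that a maximal chain $F$ has a {\it descent} at $y\in F\setminus\{u,v\}$ if the label below $y$ exceeds the label above $y$. Taking $G=F\setminus\{y\}$, we see that $F\setminus\{y\}$ lies in an earlier maximal chain if and only if $F$ has a descent at $y$. Now let $F'$ be earlier than $F$, and put $G=F\cap F'$. Then $F\ne\overline G$, so $F$ has a descent at some $y\notin F'$. Thus the list is a shelling.

(c) Build the order complex by attaching its maximal simplices in the order of (b). Each simplex after the first is attached along a nonempty union of its facets, and this union is the whole boundary exactly when the chain is decreasing. If we omit the interiors of the simplices of the decreasing chains, we are left with an increasing union of finite contractible complexes, which is contractible. Collapsing it to a point gives one $(r-2)$-sphere for each decreasing chain.

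A decreasing chain consists of a decreasing up chain from $u$ to some $x$ and a decreasing down chain from $x$ to $v$. By Proposition \ref{monotone} for the reversed order, there is exactly one for each $x$ with $u\up x\dn v$.
\end{proof}

An element of $W$ has {\it full support} if it lies in no proper standard parabolic subgroup.

\begin{cor}\label{full}
Let $n\ge2$.
\begin{itemize}
\item[(a)] The order complex of $\NC\setminus\{1,c\}$ is homotopy equivalent to a wedge of spheres of dimension $n-2$ indexed by the elements of $\NC$ of full support.
\item[(b)] The number of spheres is finite if and only if $W$ is finite.
\end{itemize}
\end{cor}
\begin{proof}
(a) Since $1\up x$ for all $x\in\NC$, we have to show that $x\dn c$ if and only if $x$ has full support. If $x\dn c$, then $c$ is below $x$ in the Bruhat order, so $x$ has full support. Otherwise $m(x,c)\ne c$, and $C(x)$ lies in a proper face of $C(c)$ by Corollary \ref{valley}. The cone $C(c)$ is generated by $\alpha_1,\dots,\alpha_n$. Hence all reflections below $x$ lie in one proper standard parabolic subgroup, and so does $x$.

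(b) Only the case of an infinite $W$ needs proof. Let $c'\le c$ be the subword of $c$ that belongs to an infinite irreducible component, and let $s$ be its first letter. The powers of $c'$ are reduced words; this is \cite[Theorem 4.8]{kp} for Weyl groups of quivers and \cite{spe} in general. Hence the reflections $(c')^js(c')^{-j}$, $j\ge0$, are distinct. They are all $\le c'\le c$, so their Kreweras complements give infinitely many covers $x\lessdot c$. By Theorem \ref{proj}(b), all but at most $n$ of these are down covers.
\end{proof}

\section{Divisible noncrossing partitions}\label{divisible}

The poset defined next is dual to Armstrong's poset of $p$-divisible noncrossing partitions \cite{arm}.

\begin{defn}
For $p\ge1$, let $\NC_p$ be the set of tuples $(u_1,\dots,u_p)$ in $W^p$ such that $u_1\cdots u_p\le c$ and $\rk(u_1\cdots u_p)=\rk u_1+\dots+\rk u_p$, ordered componentwise. Let $\widehat{\NC}_p$ be obtained from it by adjoining a greatest element $\infty$.
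\end{defn}

For finite $W$, the following statement is due to Armstrong and Thomas \cite[Section 3.7]{arm}. Their construction applies to any $W$ once Theorem \ref{main} is available.

\begin{prop}
The poset $\widehat{\NC}_p$ is EL-shellable for all $W$, $c$, and $p$.
\end{prop}
\begin{proof}
By Remark \ref{basic}, $\NC_p$ is an order ideal in $\NC^p$. For $\mathbf u=(u_1,\dots,u_p)$ in $\NC_p$, put $v_1=c(u_2\cdots u_p)^{-1}$. Then $(y,u_2,\dots,u_p)\in\NC_p$ if and only if $y\le v_1$. In particular, $\mathbf u$ lies below the element $\mathbf v=(v_1,u_2,\dots,u_p)$ of rank $n$, so $\widehat{\NC}_p$ is graded.

Label a cover that changes the $i$th coordinate from $x$ to $y$ by $(i,\lambda(x\lessdot y))$, and order these labels lexicographically. Give all covers ending at $\infty$ one further label, placed after the labels with $i=1$ and before the others. An interval of $\NC_p$ is a product of intervals of $\NC$. Its only increasing chain raises the coordinates one after another along their increasing chains, and this chain is lexicographically first.

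An increasing chain of $[\mathbf u,\infty]$ can change only the first coordinate before its last step. So it must be the increasing chain of $[\mathbf u,\mathbf v]$ followed by $\mathbf v\lessdot\infty$, and this chain is indeed increasing. Each of its covers has the least available label, because any cover that changes the first coordinate of an element of $[\mathbf u,\mathbf v]$ stays in $[\mathbf u,\mathbf v]$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{arm} D. Armstrong, {\it Generalized noncrossing partitions and combinatorics of Coxeter groups}, Mem. Amer. Math. Soc. {\bf 202} (2009), no. 949.

\bibitem{abw} C. A. Athanasiadis, T. Brady, and C. Watt, {\it Shellability of noncrossing partition lattices}, Proc. Amer. Math. Soc. {\bf 135} (2007), 939--949.

\bibitem{ars} M. Auslander, I. Reiten, and S. O. Smal\o, {\it Representation theory of Artin algebras}, Cambridge University Press, 1995.

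\bibitem{bdsw} B. Baumeister, M. Dyer, C. Stump, and P. Wegener, {\it A note on the transitive Hurwitz action on decompositions of parabolic Coxeter elements}, Proc. Amer. Math. Soc. Ser. B {\bf 1} (2014), 149--154.

\bibitem{bgp} I. N. Bernstein, I. M. Gelfand, and V. A. Ponomarev, {\it Coxeter functors and Gabriel's theorem}, Russian Math. Surveys {\bf 28} (1973), no. 2, 17--32.

\bibitem{bes} D. Bessis, {\it The dual braid monoid}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 36} (2003), 647--683.

\bibitem{bjv} P. Biane and M. Josuat-Verg\`es, {\it Noncrossing partitions, Bruhat order and the cluster complex}, Ann. Inst. Fourier {\bf 69} (2019), 2241--2289.

\bibitem{bj} A. Bj\"orner, {\it Shellable and Cohen--Macaulay partially ordered sets}, Trans. Amer. Math. Soc. {\bf 260} (1980), 159--183.

\bibitem{bb} A. Bj\"orner and F. Brenti, {\it Combinatorics of Coxeter groups}, Springer, 2005.

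\bibitem{bw} T. Brady and C. Watt, {\it $K(\pi,1)$'s for Artin groups of finite type}, Geom. Dedicata {\bf 94} (2002), 225--250.

\bibitem{cb} W. Crawley-Boevey, {\it Exceptional sequences of representations of quivers}, Representations of algebras (Ottawa, 1992), CMS Conf. Proc. {\bf 14}, 1993, 117--124.

\bibitem{cri} J. Crisp, {\it Injective maps between Artin groups}, Geometric group theory down under (Canberra, 1996), de Gruyter, 1999, 119--137.

\bibitem{dps} E. Delucchi, G. Paolini, and M. Salvetti, {\it Dual structures on Coxeter and Artin groups of rank three}, Geom. Topol. {\bf 28} (2024); arXiv:2206.14518.

\bibitem{dy1} M. Dyer, {\it Reflection subgroups of Coxeter systems}, J. Algebra {\bf 135} (1990), 57--73.

\bibitem{dy2} M. Dyer, {\it On the ``Bruhat graph'' of a Coxeter system}, Compositio Math. {\bf 78} (1991), 185--191.

\bibitem{dy3} M. Dyer, {\it Hecke algebras and shellings of Bruhat intervals}, Compositio Math. {\bf 89} (1993), 91--115.

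\bibitem{gob} T. Gobet, {\it Absolute moved spaces and noncrossing partition posets in arbitrary Coxeter groups}, preprint, 2026, arXiv:2609.37867.

\bibitem{heng} E. Heng, {\it Coxeter quiver representations in fusion categories and Gabriel's theorem}, Selecta Math. (N.S.) {\bf 30} (2024).

\bibitem{is} K. Igusa and R. Schiffler, {\it Exceptional sequences and clusters}, with an appendix by the authors and H. Thomas, J. Algebra {\bf 323} (2010), 2183--2202.

\bibitem{isen} K. Igusa and E. Sen, {\it Exceptional sequences and rooted labeled forests}, arXiv preprint, 2021.

\bibitem{it} C. Ingalls and H. Thomas, {\it Noncrossing partitions and representations of quivers}, Compos. Math. {\bf 145} (2009), 1533--1562.

\bibitem{kp} M. Kleiner and A. Pelley, {\it Admissible sequences, preprojective modules, and reduced words in the Weyl group of a quiver}, arXiv preprint, 2006.

\bibitem{lus} G. Lusztig, {\it Some examples of square integrable representations of semisimple $p$-adic groups}, Trans. Amer. Math. Soc. {\bf 277} (1983), 623--653.

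\bibitem{pao} G. Paolini, {\it The dual approach to the $K(\pi,1)$ conjecture}, arXiv:2112.05255.

\bibitem{ps} G. Paolini and M. Salvetti, {\it Proof of the $K(\pi,1)$ conjecture for affine Artin groups}, Invent. Math. {\bf 224} (2021), 487--572.

\bibitem{sch} A. Schofield, {\it Semi-invariants of quivers}, J. London Math. Soc. (2) {\bf 43} (1991), 385--395.

\bibitem{spe} D. E Speyer, {\it Powers of Coxeter elements in infinite groups are reduced}, Proc. Amer. Math. Soc. {\bf 137} (2009), 1295--1302.

\bibitem{weg} P. Wegener, {\it Prefixes of Coxeter elements are Coxeter elements of the reflection subgroups they generate}, preprint, 2026, arXiv:2610.19755.

\end{thebibliography}

\end{document}
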